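\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theo}{Theorem}
\newtheorem{Lemm}{Lemma}
\newtheorem{Prop}{Proposition}
\theoremstyle{definition}
\newtheorem{Defin}{Definition}
\newtheorem{rema}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bp}{\mathbf p}
\newcommand{\X}{\mathcal X}
\newcommand{\B}{\mathcal B}
\newcommand{\Wb}{\overline W}
\newcommand{\Vb}{\overline V}
\newcommand{\Jb}{\overline J}
\newcommand{\Ib}{\overline I}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\lel}{\preccurlyeq}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title[Branching of classical Euler flows]{On the branching of classical solutions of the unforced 3D Euler equations at an isolated singularity}
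\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{76B03; 35Q31; 35A02}
\keywords{3D incompressible Euler equations, Yudovich type data, non-uniqueness, continuation after blow-up}

\begin{document}

\begin{abstract}
By Yudovich's argument, an Euler flow is determined by its initial state for as long as its vorticity stays bounded. We prove that in three dimensions, with no external force, this bound can fail at a single point of space-time, and that this is enough to destroy uniqueness. For every $p<\infty$ we construct a continuum of energy conserving solutions on $[-1,1]\times\R^3$ which are continuous in time with values in $W^{1,p}$, smooth outside the origin, and of class $C^{1,\alpha}$ at every time $t\neq0$, with $\|\nabla u(t)\|_{L^\infty}\le C/|t|$. They coincide for $t\le 0$ and are pairwise different at every $t>0$.
\end{abstract}

\maketitle

\section{Introduction}

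A homogeneous ideal fluid which fills $\R^d$, and on which no force acts, obeys the system
\begin{equation}\label{E}
\left\{\begin{array}{l}
\partial_tu+u\cdot\nabla u+\nabla P=0,\\
\nabla\cdot u=0.
\end{array}\right.
\end{equation}
The unknowns are the velocity $u$ and the pressure $P$. A finite energy datum of class $C^{1,\alpha}$, $0<\alpha<1$, generates a unique local solution of the same class, called classical. It lives as long as its vorticity $\curl u$ belongs to $L^1_tL^\infty_x$ (see \cite{BKM,MB}). Past that time one has to use weak solutions, that is, divergence-free fields $u\in C_tL^2_x$ with
$$
\iint(\partial_t\chi+u\cdot\nabla\chi)\cdot u\,dx\,dt=0
$$
for all divergence-free test fields $\chi$.

Yudovich's energy method \cite{Y1} gives, in any dimension, the uniqueness of weak solutions with bounded vorticity. It extends to mildly unbounded vorticities \cite{Y2,V1}. These criteria bear on the solution and not on the datum, so they have to be matched with a persistence result. Bernicot and Keraani \cite{BK} accordingly asked for classes in which existence, uniqueness and persistence of regularity hold together. In the plane they found one between $L^\infty$ and BMO; see also \cite{BH}, and \cite{SK} for ill-posedness in BMO itself. For planar vorticities in $L^p$ uniqueness fails. This was shown with a force by Vishik \cite{V2}, and recently without force by Coiculescu \cite{Co}, Choi \cite{Ch} and Hou, Qin, Song and Zhang \cite{HQSZ}. In the unforced examples the singularity must be put in the datum, because a planar flow cannot create it.

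In dimension three the closest analogue of the planar theory concerns axisymmetric flows without swirl. They are globally well posed for smooth data \cite{UY}, and for bounded vorticity under the extra condition $\curl u/r\in L^{3,1}$ \cite{Da}. Elgindi \cite{El} discovered that without this condition a classical solution can blow up. Finite energy examples are given in \cite{EGM,CMZ}, and the range $\alpha<1/3$ is covered in \cite{Sh,Chen,SWZZ,BC}. Outside this symmetry class, blow-up from smooth data is obtained in \cite{OAI,Zh,AlBC}. Energy conserving weak continuations past a singularity are noted in \cite{BC}. Two questions then arise. Can the flow become classical again? If it does, is it determined by its past?

We answer yes to the first question and no to the second, within the following class.

\begin{Defin}
Let $3<p<\infty$ and $0<\alpha<1$. We denote by $\mathcal S_{p,\alpha}$ the set of weak solutions of \eqref{E} on $[-1,1]\times\R^3$ such that
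\begin{itemize}
\item[(i)] $u\in C([-1,1];L^2\cap W^{1,p})$, the energy $\|u(t)\|_{L^2}^2$ is constant, and the vorticity is supported in a fixed ball;
\item[(ii)] $u(t)\in C^\infty(\R^3\setminus\{0\})$ for every $t$;
\item[(iii)] $\|u(t)\|_{C^{1,\alpha}}$ is locally bounded on $[-1,1]\setminus\{0\}$, and $\sup_{t\ne0}|t|\,\|\nabla u(t)\|_{L^\infty}<\infty$.
\end{itemize}
\end{Defin}

Here is our main result.

\begin{Theo}\label{main}
For every $p\in\,]3,\infty[$ there exist $\alpha>0$ and a family $(u^c)_{c\in[0,1]}$ in $\mathcal S_{p,\alpha}$, axisymmetric without swirl, such that for $c\neq c'$
$$
u^c(t)=u^{c'}(t)\quad\text{for all }t\in[-1,0],\qquad u^c(t)\neq u^{c'}(t)\quad\text{for all }t\in\,]0,1].
$$
\end{Theo}

We add three comments.

\begin{rema}
The common datum $u(-1)$ is classical. In particular its vorticity is bounded and compactly supported, and this property is lost at one instant only. All the branches satisfy the local energy equality, since they belong to $C_tW^{1,p}$ with $p>3$. So neither an energy condition nor the requirement of being classical after the singularity selects a continuation. In the weak--strong uniqueness criterion \cite{Li}, the condition $\nabla u\in L^1_tL^\infty_x$ cannot be relaxed to $L^{1,\infty}_tL^\infty_x\cap L^\infty_tL^p_x$, even if the latter is imposed on both solutions. Reversing time, we also see that different classical flows can merge in finite time.
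\end{rema}

\begin{rema}
The proof borrows from several sources. Prescribing a multiscale array of rings at the singular time and solving away from it is the idea of C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. The reduction of the velocity to a linear strain goes back to \cite{KS,El}. The relay of an instability from small to large scales is the mechanism of \cite{Co,Ch,HQSZ}. As in \cite{Co} we use smooth radial vortices whose amplitudes have a ratio close to $1$, and as in \cite{Ch,HQSZ} we select a quiet solution by a topological argument. Our unstable vortex is of the type built in \cite{CFMS}, and it is placed in the section of a thin ring as in \cite{ABC}.

The main new ingredient is Theorem \ref{reg}, which gives singular states that are regularized in \emph{both} directions of time. The strain used in \cite{El,CMZ} is linear in the vorticity, so it changes sign under time reversal. We use rings for which this strain vanishes identically. Their self-induced motion creates a strain which is quadratic in the vorticity, and therefore has the same effect in the past and in the future.
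\end{rema}

\begin{rema}
The exponent $\alpha$ is small, and $u(-1)$ is not smooth at the origin (by \cite{UY} it cannot be). We do not determine which branches are inviscid limits. Vortex stretching is essential here, so the argument says nothing on uniqueness for unforced planar flows with initial vorticity in BMO.
\end{rema}

Section 2 describes the Biot--Savart law and the two profiles from which the solutions are made. Section 3 contains the two-sided regularization estimate. Theorem \ref{main} is proved in Section 4.

\section{The building blocks}

All our flows are axisymmetric without swirl, with $u^r$ even and $u^z$ odd in $z$. They are described by $\omega=\partial_zu^r-\partial_ru^z$ on the quadrant $\Pi=\{x=(r,z):r,z>0\}$. From now on $dx=dr\,dz$, $\dv$ is the planar divergence and $\nabla^\perp=(-\partial_z,\partial_r)$. System \eqref{E} becomes
\begin{equation}\label{ax}
\partial_t\omega+\dv(u\omega)=0,\qquad u=\bu[\omega]:=\frac1r\nabla^\perp\int_\Pi G(x,x')\omega(x')\,dx',
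\end{equation}
where $G(x,x')=G_0(x,x')-G_0(x,(r',-z'))$ and (see \cite{FS})
$$
G_0(x,x')=\frac{rr'}{2\pi}\int_0^\pi\frac{\cos\vartheta\,d\vartheta}{\big(|x-x'|^2+2rr'(1-\cos\vartheta)\big)^{1/2}}.
$$
The flow preserves $r\,dx$ and transports $q=\omega/r$. Data in $C_c^\infty(\Pi)$ generate global smooth solutions, which depend continuously on the data \cite{UY,MB}. We set $H(x)=r^2z$. A stream function of the form $H\Phi$ gives the velocity
\begin{equation}\label{HPhi}
u^r=-r(\Phi+z\partial_z\Phi),\qquad u^z=z(2\Phi+r\partial_r\Phi).
\end{equation}

\begin{Lemm}\label{BS}
{\rm(i)} $G$ is symmetric and homogeneous of degree $1$. For $|x|<|x'|/2$ one has $G=H(x)H(x')\Gamma(x,x')$, where $\Gamma$ is smooth on this subset of $\R^2\times\R^2$ and $\Gamma(0,x')=\frac32|x'|^{-5}$.

{\rm(ii)} Near the diagonal of $\Pi\times\Pi$, $G=-a\ln|x-x'|+b$ with $a,b$ smooth and $a(x,x)=\frac r{2\pi}$.

{\rm(iii)} If $\supp\omega\subset\{r\le R\}$ has three-dimensional volume $\mathcal V$, then
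$$
|u^r|/r+|u|/R\le C\|q\|_{L^\infty}\min(R,\mathcal V^{1/3}).
$$

{\rm(iv)} If $\supp\omega\subset\{|x|\le R\}$ and $|\omega|\le M$, then $\|\nabla u\|_{L^\infty}\le CM\ln(2+R\|\nabla\curl u\|_{L^\infty}/M)$.
\end{Lemm}

\begin{proof}
These facts are classical. For (i), expand the integrand in powers of $rr'\cos\vartheta$. The quotient $G_0/(rr')^2$ is smooth and equals $\frac14(r'^2+(z-z')^2)^{-3/2}$ at $r=0$, and $G$ is odd in $z$ and in $z'$. Item (ii) is the logarithmic expansion of the complete elliptic integrals. Item (iii) follows from the bounds $|u|\le C|\cdot|^{-2}*|\omega|$ and $|u^r|/r\le C|\cdot|^{-2}*|q|$, with convolutions in $\R^3$; for the second see \cite{SY,Da}. For (iv) see \cite{MB}.
\end{proof}

\subsection{A profile which creates strain at second order}
Let $D_\ka(r,z)=(e^{-\ka}r,e^{2\ka}z)$. For a function $f$ on $\Pi$, let $f^\ka=e^{-\ka}f\circ D_\ka^{-1}$ be the push-forward of the density $f$. We set
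$$
v_\ka[f]=D_\ka^{-1}\bu[f^\ka]\circ D_\ka,\qquad \varphi_\ka(x)=\frac{3H(x)}{2|D_\ka x|^5},\qquad
\Lambda_f(\ka',\ka)=\int_\Pi f\;v_{\ka'}[f]\cdot\nabla\varphi_\ka\,dx .
$$
By \eqref{HPhi} and Lemma \ref{BS}, $\int\varphi_\ka f=\int\varphi_0f^\ka$ is the inward radial strain created by $f^\ka$ at the origin. For $f\in C_c^\infty(\Pi)$ the function $\Lambda_f$ is smooth, and $\Lambda_{-f}=\Lambda_f$.

\begin{Prop}\label{profile}
There exists $g\in C_c^\infty(\Pi)$ with $\int\varphi_\ka g=0$ for all $\ka\in\R$, such that the problem
\begin{equation}\label{ode}
\sigma\ka_*'(\sigma)=2\int_0^\sigma\!\!\int_0^{\sigma'}\Lambda_g\big(\ka_*(\sigma''),\ka_*(\sigma')\big)\,d\sigma''d\sigma',\qquad \ka_*(0)=0,
\end{equation}
has a nondecreasing $C^1$ solution on $[0,\infty[$, with $\sigma\ka_*'(\sigma)\ge4$ for large $\sigma$.
\end{Prop}

\begin{proof}
Let $\Theta(\ka)=\min(e^{5\ka},e^{-10\ka})$. On compact subsets of $\Pi$, uniformly in $\ka\in\R$, the function $\varphi_\ka/\Theta(\ka)$ is bounded with all its derivatives and is bounded below by a positive constant.

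\smallskip\noindent\textbf{Step 1.} Let $f\in C_c^\infty(\Pi)$. We claim that, locally uniformly in $\Pi$,
\begin{equation}\label{flat}
\lim_{\ka\to-\infty}e^{-2\ka}v_\ka[f]=v^\flat[f]:=\frac1r\nabla^\perp\psi^\flat,\qquad\psi^\flat=r\int_0^\infty\min(z,z')f(r,z')\,dz'.
\end{equation}
Indeed $e^{-2\ka}v_\ka[f]=r^{-1}\nabla^\perp(r^2\chi)$, where $-(\partial_z^2+e^{6\ka}\Delta_{\R^4})\chi=f/r$ and $\chi|_{z=0}=0$, the variable $r$ being the radius in $\R^4$. After a Fourier transform in $\R^4$, the Green function is $(e^{-a|z-z'|}-e^{-a(z+z')})/2a$, where $a$ is $e^{3\ka}$ times the modulus of the frequency. It converges boundedly to $\min(z,z')$ as $a\to0$, together with its $z$-derivative. So \eqref{flat} follows by dominated convergence. For $\ka\ge0$, Lemma \ref{BS} (iii) gives $|v_\ka[f]|\le Ce^{-\ka}$ on $\supp f$.

\smallskip\noindent\textbf{Step 2.} We look for $f$ such that, for some $c>0$ and all $\ka\in\R$,
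\begin{equation}\label{pos}
\int\varphi_\ka f=0,\qquad \nu_f(\ka):=\int f\,v^\flat[f]\cdot\nabla\varphi_\ka\ge c\,\Theta(\ka).
\end{equation}
Consider first a thin layer along the curve $H=1$,
$$
f_\iota=\gamma(r)\,\iota^{-1}\chi(s),\qquad s=(z-r^{-2})/\iota,
$$
with $\gamma,\chi$ smooth and compactly supported and $\int\chi=1$. Write $\varphi=\varphi_\ka$, and let $\mathcal D$ be the derivative in $r$ at fixed $s$. On the layer,
$$
r\,v^\flat\cdot\nabla\varphi=\mathcal D\psi^\flat\,\partial_z\varphi-\partial_z\psi^\flat\,\mathcal D\varphi,\qquad
\mathcal D\psi^\flat=(\gamma/r)'+O(\iota),\qquad\partial_z\psi^\flat=r\gamma\int_s^\infty\chi .
$$
Hence, up to an error $O(\iota)\Theta(\ka)$, $\nu_{f_\iota}(\ka)$ equals the following integral along $z=r^{-2}$:
$$
\int\Big[\frac\gamma r\Big(\frac\gamma r\Big)'\partial_z\varphi-\frac{\gamma^2}2\mathcal D\varphi\Big]dr
=-\frac12\int\gamma^2\big[r^{-2}\mathcal D\partial_z\varphi+\mathcal D\varphi\big]dr .
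$$
Put $y=\ln r$ and $F(y)=\varphi(e^y,e^{-2y})$. Since $\varphi$ is homogeneous of degree $-2$, we have $\partial_z\varphi=-\frac13e^{2y}(2F+F')$ on the curve. The last integral is therefore
\begin{equation}\label{sheet}
\frac16\int\gamma^2\,(F''+F'+4F)\,dy .
\end{equation}
Take $\gamma^2=e^{y/2}\beta(y)$, with $\beta=\cos^4(y/2)$ for $|y|\le\pi$ and $\beta=0$ elsewhere. Then $\beta''\ge-\beta$, and
$$
(\partial_y^2-\partial_y+4)\gamma^2=e^{y/2}(\beta''+\tfrac{15}4\beta)\ge2\gamma^2 .
$$
So \eqref{sheet} is at least $\frac13\int\gamma^2F\,dy\ge c\,\Theta(\ka)$. This lower bound survives, with a smaller $c$, when $\gamma$ is replaced by a uniformly close smooth function. We then fix $\iota$ so small that $\nu_{f_\iota}\ge c\,\Theta$.

Finally let $f=f_\iota-f_\iota(R\,\cdot)$, with $R$ so large that the supports of the two terms have disjoint projections on the $r$-axis. By homogeneity $\int\varphi_\ka f=0$. Since $v^\flat$ is local in $r$, there is no cross term and $\nu_f=2\nu_{f_\iota}$. This proves \eqref{pos}.

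\smallskip\noindent\textbf{Step 3.} Let $g=e^{7K/2}f^{-K}$ with $K$ large. Then $\int\varphi_\ka g=0$ and $\Lambda_g(\ka',\ka)=e^{7K}\Lambda_f(\ka'-K,\ka-K)$. Put $M(\ka)=\min(e^{5\ka},e^{15K-10\ka})$. By Steps 1 and 2 there are $c,C,K_0>0$, independent of $K$, such that
$$
\Lambda_g(\ka',\ka)\ge c\,e^{2\ka'}M(\ka)\quad\text{if }\ka'\le K-K_0,\qquad|\Lambda_g(\ka',\ka)|\le C\min(e^{2\ka'},e^{3K-\ka'})M(\ka).
$$
Problem \eqref{ode} is solved locally by contraction. Its solution continues as long as it is nonnegative, because $\Lambda_g$ is bounded on $[0,\infty[^2$.

Let $y=\ln\sigma$. While $\ka_*\le K-K_0$, the solution increases and $\partial_y^2\ka_*\ge c\,\sigma^2e^{5\ka_*}$. Also $\ka_*\le C\sigma^2$ while $\ka_*\le1$. So $\ka_*$ reaches $1$ at some $\sigma_1\in[c,C]$, with $\partial_y\ka_*\ge c$. Multiplying the differential inequality by $\partial_y\ka_*$, we get $\partial_y\ka_*\ge c\,e^{5\ka_*/2}$ beyond $\sigma_1$. Thus $\ka_*$ reaches $K-K_0$ at some $\sigma_2\le C$, with a slope $\gamma_*:=\partial_y\ka_*\ge c\,e^{5K/2}$.

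Beyond $\sigma_2$, and as long as $\partial_y\ka_*\ge\gamma_*/2$, we have $\int_{\sigma_2}^\sigma e^{3K-\ka_*}d\sigma'\le Ce^{2K}/\gamma_*$. Therefore
$$
(\sigma\ka_*')'\ge2M(\ka_*)\big(c\,\sigma_1-Ce^{-K/2}\big)>0
$$
if $K$ is large. It follows that $\sigma\ka_*'\ge\gamma_*\ge4$ for all $\sigma\ge\sigma_2$.
\end{proof}

\subsection{An unstable planar vortex}
For $W$ defined on $\R^2$ let $\bv[W]=\nabla^\perp(-\Delta)^{-1}W$, and put
$$
\B(W,W')=\frac1{4\pi}\iint\Big(3\frac{(y_2-y_2')^2}{|y-y'|^2}-\ln|y-y'|\Big)W(y)W'(y')\,dy\,dy' .
$$
Let $B$ be the closed disc of radius $3$ centered at $0$, and $\X$ the space of elements of $H^{-1}(\R^2)$ supported in $B$. For a radial $\Wb$ we write $\Vb=\bv[\Wb]$ and $Lf=-\dv(\Vb f+\bv[f]\Wb)$.

\begin{Prop}\label{vortex}
There exist a radial $\Wb\in C_c^\infty(B(0,2))$ with zero mean, a non-real eigenvalue $\lambda$ of $L$ with $\re\lambda=1$, an eigenfunction $w$ and a complex functional $\varpi\in\X^*$ with the following properties.

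{\rm(i)} For real $f\in\X$ and $\tau\ge0$, $\|e^{\tau L}f-\re(\varpi(f)e^{\lambda\tau}w)\|_\X\le Ce^{\tau/2}\|f\|_\X$.

{\rm(ii)} For each $\gamma\in\,]0,1[$ there is an invariant splitting $\X=\X^u\oplus\X^c$ such that, for $\tau\ge0$, $\|e^{-\tau L}|_{\X^u}\|\le C_\gamma$ and $\|e^{\tau L}|_{\X^c}\|\le C_\gamma e^{\gamma\tau}$. The space $\X^u$ has finite dimension and contains $\re w$. Its elements lie in $C_c^\infty(B(0,2))$ and have zero mean and zero first moments.

{\rm(iii)} $\B(\Wb,w)\ne0$, and $\varpi(\dv(\Wb Sy))\ne0$ for every real symmetric matrix $S$ which is not a multiple of the identity.
\end{Prop}

\begin{proof}
Let first $\Wb\in C_c^\infty(B(0,2))$ be any radial function with zero mean. The differential rotation generated by $-\Vb\cdot\nabla$ grows polynomially on each Sobolev space. The operator $f\mapsto\bv[f]\cdot\nabla\Wb$ gains one derivative, so it is compact on $\X$. A compact perturbation of the generator does not change the essential growth bound. Hence, for $\gamma'>0$, the spectrum of $L$ in $\{\re>\gamma'\}$ consists of finitely many eigenvalues of finite multiplicity, and the growth bound on the complementary spectral subspace is at most $\gamma'$ \cite[IV.2, V.3]{EN}. Inverting the transport part repeatedly, we see that the corresponding generalized eigenfunctions are smooth and supported in $\supp\nabla\Wb$. They lie in the range of $L$, which is annihilated by $1,y_1,y_2$ because the kernel of $\bv$ is odd. With $\gamma'=\gamma/2$ this gives (ii).

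We now choose $\Wb$. Use polar coordinates $(s,\vartheta)$ and put $\Omega=s^{-2}\int_0^s\Wb s'ds'$. The operator $L$ preserves the angular modes and vanishes on the mode $0$. On the mode $m\ge1$, unstable generalized eigenfunctions have the form $s^{-1}\Wb'(s)\chi(s)e^{im\vartheta}$, and $L$ acts on $\chi$ as $iL_m$, where
$$
L_m\chi(s)=m\Omega(s)\chi(s)+\frac12\int\min\Big(\frac s{s'},\frac{s'}s\Big)^m\chi(s')\,d\Wb(s').
$$
Negative modes are obtained by conjugation. For $d\Wb=-3\delta_1+\delta_{\sqrt3}$, which gives zero mean, $L_m$ is the matrix
$$
\begin{pmatrix}m-\frac32&\frac12\,3^{-m/2}\\[2pt]-\frac32\,3^{-m/2}&\frac12\end{pmatrix},\qquad\text{with discriminant }(m-2)^2-3^{1-m}.
$$
Its eigenvalues are real, except for $m=2$ where they are $\frac12\pm\frac i{2\sqrt3}$.

Replace the two Dirac masses by smooth bumps of constant sign and width $\iota$, and adjust the second mass by $o(1)$ to keep zero mean. In variables stretched across the bumps, $L_m$ converges in norm as $\iota\to0$. The limit acts as the above matrix on pairs of constants, and as a real diagonal matrix on pairs with zero weighted average. Moreover the skew-adjoint part of $L_m$ in $L^2(|d\Wb|)$ only couples the two bumps, so its norm is $O((2/3)^m)$, uniformly in small $\iota$. Thus, for small $\iota$, $L$ has two simple non-real eigenvalues $\lambda,\bar\lambda$, on the modes $2$ and $-2$, with real part larger than $1/4$. The rest of its spectrum has real part at most $1/10$. We multiply $\Wb$ by a constant to get $\re\lambda=1$, and (i) follows.

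Let $\chi$ correspond to $w$. We claim that $\int s^2\chi\,d\Wb\ne0$. Otherwise the stream function of $w$ would vanish for large $s$. It solves Rayleigh's equation, a linear second order ODE which is regular because $\re\lambda>0$, and so $w$ would be zero. In particular $\int y_1y_2w\neq0$. The logarithm does not contribute to $\B(\Wb,w)$, by orthogonality of the modes. Symmetrizing the kernel of $\bv$, we obtain
$$
\B(\Wb,w)=\frac34\int y_1y_2\,Lw=\frac{3\lambda}4\int y_1y_2\,w\ne0 .
$$
Finally, $L_2$ is symmetric for the bilinear form $\int\chi_1\chi_2\,d\Wb$. So $\varpi$, which sees only the mode $2$, acts on $\chi_1$ as a nonzero multiple of $\int\chi_1\chi\,d\Wb$. The mode $2$ of $\dv(\Wb Sy)$ corresponds to a nonzero multiple of $\chi_1=s^2$, and the claim applies again.
\end{proof}

The profiles $g$ and $\Wb$ are now fixed. We call \emph{absolute} a constant which depends only on them. The symbols $\lesssim$, $\approx$ and $O(\cdot)$ refer to absolute constants.

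\section{Arrays of rings}

Let $0<\rho\le\ep\le h$ be small, let $x_*=(1,1)$, and put
$$
\mu=1+h,\qquad\eta=\ep^4,\qquad\ell_j=\rho^j,\qquad A_j=\mu^j,\qquad b_j=\ep A_j,\qquad T=\sqrt h/\ep .
$$

\begin{Defin}
An \emph{array} is a solution $\omega=\sum_{j=0}^n\omega_j$ of \eqref{ax}, with $\partial_t\omega_j+\dv(u\omega_j)=0$ and
$$
\omega_j(0,x)=b_j\,g\Big(\frac x{\ell_j}\Big)\quad(j\text{ even}),\qquad
\omega_j(0,x)=A_jW_j\Big(\frac{x-\ell_jx_*}{\eta\ell_j}\Big)\quad(j\text{ odd}),
$$
where $W_j\in C_c^\infty(B(0,2))$ and $\|W_j\|_{C^1}\le\|\Wb\|_{C^1}+1$.
\end{Defin}

The even rings produce the regularization. The odd ones, which are thin and faster, will produce the branching. We set $q_j=\omega_j/r$ and
$$
s_j(t)=\int\varphi_0\,\omega_j(t)\,dx,\qquad\ka_j(t)=\int_0^t\sum_{i<j}s_i,\qquad\jt_j=1+\frac{b_j|t|}{\sqrt h}.
$$

\begin{Theo}\label{reg}
If $h$ is smaller than an absolute constant, every array satisfies, for $|t|\le T$ and all $j$,
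\begin{equation}\label{decay}
\|\omega_j\|_{L^\infty}\lesssim\frac{A_j}{\jt_j^{2}},\qquad
\|\nabla\bu[\omega_j]\|_{L^\infty}\le\frac{C_\ep A_j}{\jt_j^{3/2}},\qquad
\|\nabla q_j\|_{L^\infty}\le\frac{A_j}{\ell_j^{2}}\,(2\jt_j)^{C_\ep},
\end{equation}
with $C_\ep$ independent of $j$ and $n$. For even $j$, one can replace $A_j$ by $b_j$ and $C_\ep$ by an absolute constant. Moreover
\begin{equation}\label{kappa}
|\dot\ka_j|\lesssim\frac{b_j}{\sqrt h\,\jt_j},\qquad|\ka_{j+1}-\ka_j|\le1,
\end{equation}
and every particle $(r(t),z(t))$ of the ring $j$ satisfies
\begin{equation}\label{part}
\Big|\ln\frac{r(t)e^{\ka_j(t)}}{r(0)}\Big|+\Big|\ln\frac{z(t)e^{-2\ka_j(t)}}{z(0)}\Big|\lesssim\min(b_j|t|,\sqrt h).
\end{equation}
\end{Theo}

\begin{proof}
The function $-\omega(-t)$ is an array built on $-g$ and $-W_j$, and $-g$ has the properties stated in Proposition \ref{profile}. So it is enough to consider $t\ge0$. Let
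$$
\sigma_j(t)=t\Big(\sum_{i<j,\ i\text{ even}}b_i^2\Big)^{1/2}.
$$
Summing the geometric series and using $t\le T$, we see that $1+\sigma_j\approx\jt_j$. Fix $c_0>0$ such that $e^{\ka_*(\sigma)}\ge4c_0(1+\sigma)^2$ for all $\sigma\ge 0$. We argue by continuity, assuming on some interval $[0,t_0]$ and for all $j$ that
\begin{equation}\label{boot}
e^{\ka_j}\ge c_0(1+\sigma_j)^2\quad\text{and}\quad\text{the left side of \eqref{part} is at most }1 .
\end{equation}

\smallskip\noindent\textbf{Step 1: the particles.}
On $\supp\omega_j$ we have $r\approx\ell_je^{-\ka_j}$ and $z\approx|x|\approx\ell_je^{2\ka_j}$. Since $\int|\omega_j|dx$ is conserved,
\begin{equation}\label{mass}
\int H|\omega_j|\lesssim b_j\ell_j^5,\qquad\int\varphi_0|\omega_j|\lesssim b_je^{-10\ka_j},
\end{equation}
with an extra factor $\ep^7$ if $j$ is odd. Hence $|\ka_{j+1}-\ka_j|\le\int|s_j|\,dt\lesssim\sqrt h$. In particular the distances of the rings $i<j$ to the origin have a ratio $\lesssim(e^2\rho)^{j-i}$.

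Let $H\Phi_j$ be the stream function of $\omega-\omega_j$. We apply Lemma \ref{BS} (i) and \eqref{mass} to each ring $i\neq j$, and sum two geometric series. In the region $|x|\approx\ell_je^{2\ka_j}$ this gives, for $m\ge1$,
\begin{equation}\label{ext}
|\Phi_j-\dot\ka_j|+|x|^m|\nabla^m\Phi_j|\le C_m\,\rho\,b_je^{-10\ka_j}.
\end{equation}
For the velocity of the ring itself, Lemma \ref{BS} (iii) bounds $|u^r|/r+|u^z|/z$ on $\supp\omega_j$. The bound is $Cb_je^{-\ka_j}$ if $j$ is even. If $j$ is odd it is
$$
CA_j\min(e^{-\ka_j},\eta^{2/3})\le Cb_je^{-5\ka_j/8}.
$$
All these quantities are $\lesssim b_j\jt_j^{-5/4}$. By \eqref{HPhi}, integration in time gives \eqref{part}, which improves the second half of \eqref{boot}.

\smallskip\noindent\textbf{Step 2: the strain of one ring.}
For even $j$ write $\omega_j(t,x)=b_j\,g_j(t)^{\ka_j(t)}(x/\ell_j)$. By Step 1, $g_j(t)$ is bounded and is the push-forward of $g$ by a flow $Y_t$, with $|Y_t-{\rm id}|\lesssim\sqrt h$ on $\supp g$. The velocity of this flow is $b_j(v_{\ka_j}[g_j]+O(\rho))$. Since $\int\varphi_\ka g=0$,
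\begin{equation}\label{sj}
s_j(t)=b_j\int\big(\varphi_{\ka_j(t)}\circ Y_t-\varphi_{\ka_j(t)}\big)\,g .
\end{equation}
Using \eqref{mass} for the odd indices, we get for all $j$
\begin{equation}\label{crude}
|s_j|\lesssim\sqrt h\,b_je^{-10\ka_j},\qquad\text{and hence}\qquad|\dot\ka_j|\lesssim b_j/\sqrt h .
\end{equation}

Let $\sigma_*$ be a large constant, to be fixed in Step 3. We write $o(1)$ for quantities which tend to $0$ with $h$, for fixed $\sigma_*$, uniformly in everything else. If $\sigma_j(t)\le\sigma_*$, then $|\ka_j|\lesssim\sigma_*$ on $[0,t]$ by \eqref{crude}. For such $\ka$ the kernel of $v_\ka$ is smooth off the diagonal and $O(|x-x'|^{-1})$, with constants depending on $\sigma_*$. So $v_{\ka_j}[g_j]=v_{\ka_j}[g]+o(1)$, and \eqref{sj} gives
\begin{equation}\label{second}
s_j(t)=b_j^2\,t\Big(\int_0^1\Lambda_g\big(\ka_j(\theta t),\ka_j(t)\big)d\theta+o(1)\Big),\qquad j\text{ even},\ \sigma_j(t)\le\sigma_* .
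\end{equation}

\smallskip\noindent\textbf{Step 3: the total strain.}

$\bullet$ \emph{Case 1: $\sigma_j(t)\le\sigma_*$.} Equation \eqref{ode} can be written
$$
\sigma\ka_*'(\sigma)=\int_0^\sigma\Big(\int_0^1\Lambda_g\big(\ka_*(\theta\sigma'),\ka_*(\sigma')\big)d\theta\Big)d(\sigma'^2).
$$
For even $i<j$ we have $\sigma_{i+1}^2-\sigma_i^2=b_i^2t^2=o(1)$. By \eqref{second}, $t\dot\ka_j$ is a Riemann sum for this integral at $\sigma=\sigma_j$, with $\ka_i$ in place of $\ka_*(\sigma_i)$. Let $e_j(t)$ be the supremum of $|\ka_i-\ka_*(\sigma_i)|$ over $i\le j$ and over $[0,t]$. Since $\Lambda_g$ is locally Lipschitz, for $i\le j$
$$
t\,\Big|\frac d{dt}\big(\ka_i-\ka_*(\sigma_i)\big)\Big|\le C(\sigma_*)\,\sigma_j^2\,\big(e_j+o(1)\big)+C\ep^7b_jt/h ,
$$
where the last term accounts for the odd rings. By Gronwall's lemma,
\begin{equation}\label{close}
\ka_j=\ka_*(\sigma_j)+o(1),\qquad t\dot\ka_j=\sigma_j\ka_*'(\sigma_j)+o(1).
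\end{equation}
In particular $e^{\ka_j}\ge2c_0(1+\sigma_j)^2$.

$\bullet$ \emph{Case 2: $\sigma_j(t)>\sigma_*$.} Let $j_0$ be the last index with $\sigma_{j_0}(t)\le\sigma_*$. Then $\sigma_{j_0}\ge\sigma_*/2$. If $\sigma_*$ is large, Proposition \ref{profile} and \eqref{close} give $3\le t\dot\ka_{j_0}\le C(\sigma_*)$. By \eqref{crude} and \eqref{boot},
$$
t\sum_{i\ge j_0}|s_i|\lesssim h\sum_{i\ge j_0}\jt_i^{-19}\lesssim\sigma_*^{-19},
$$
with a constant independent of $\sigma_*$. We fix $\sigma_*$ so that this sum is at most $1$, and then take $h$ small. We obtain $2\le t\dot\ka_j\lesssim1$. So the inequality $e^{\ka_j}\ge2c_0(1+\sigma_j)^2$ persists after $\sigma_j$ has passed $\sigma_*$.

This closes the continuity argument. It also proves \eqref{kappa} and, since $\omega_j=rq_j$, the first bound in \eqref{decay}.

\smallskip\noindent\textbf{Step 4: the gradients.}
Let $a_j=b_j$ for even $j$ and $a_j=A_j$ for odd $j$, and set $y=\ln(2+\ell_j^2\|\nabla q_j\|_{L^\infty}/a_j)$. The ring $j$ lies in $\{|x|\lesssim\ell_j\jt_j^C\}$. By Lemma \ref{BS} (iv), \eqref{ext} and the transport equation for $q_j$,
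$$
\|\nabla\bu[\omega_j]\|_{L^\infty}\lesssim a_j\jt_j^{-2}(y+\ln\jt_j),\qquad
\dot y\lesssim\frac{b_j}{\sqrt h\,\jt_j}+\|\nabla\bu[\omega_j]\|_{L^\infty}.
$$
Since $\int_0^\infty a_j\jt_j^{-2}dt\le a_j/b_j$, Gronwall's lemma gives $y\le C\ln(2\jt_j)$, with $C$ depending only on $a_j/b_j$. The remaining bounds in \eqref{decay} follow.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first describe one thin ring. We then build arrays whose thin rings stay close to $\Wb$, and pass to the limit $n\to\infty$. Last, we show that a perturbation of the smallest ring reaches the ring $1$ in a time independent of $n$.

The parameter $h$ is a small absolute constant, restricted by Theorem \ref{reg} and by Proposition \ref{relay} below. We set
$$
\rho=\ep^{4/h},\quad\zeta=\eta^4\rho^{10},\quad N=\ln(1/\zeta),\quad\tau_*=2N/h,\quad T_j=\tau_*/A_j,\quad m_j=\eta^4A_j\ell_j^5 .
$$
The parameter $\ep$ is chosen last, small in terms of $h$ and $p$. Note that $N$ is a fixed multiple of $\ln(1/\ep)$. We write $a\lel b$, or $a=O^*(b)$, if $|a|\le CN^Cb$ with $C$ depending only on $h$. No constant depends on $j$ or $n$. From now on the functions $W_j$ have zero mean and zero first moments.

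\subsection{A priori estimates}
Fix a closed rectangle $\mathcal R\subset\Pi$ whose interior contains $x_*$ and $\supp g$. Let
$$
U_j(t,\xi)=\ell_j^{-1}\bu[\omega-\omega_j](t,\ell_j\xi),\qquad
[f]_j=\ell_j^{-2}\sup_{\|\chi\|_{C^3(\mathcal R)}\le1}\Big|\int\chi(x/\ell_j)f(x)\,dx\Big| .
$$
For $0\le t\le2T_j$ we have $b_jt\lel\ep$. Theorem \ref{reg} and \eqref{ext} then give
\begin{equation}\label{geo}
\supp\omega_j\subset\ell_j\mathcal R,\qquad\supp\omega_i\subset\{|x|\lesssim\ell_j\}\ \ (i\ge j),\qquad\|U_j\|_{C^3(\mathcal R)}\lel\ep A_j .
\end{equation}

Let $j$ be odd. We define the center of the ring by $\dot\xi=U_j(t,\xi)$, $\xi(0)=x_*$, so that $|\xi-x_*|\lel\ep$. For $\tau=A_jt\in[0,\tau_*]$ we write
$$
\omega_j\big(t,\ell_j(\xi+\eta y)\big)=A_jW(\tau,y).
$$
Then
\begin{equation}\label{W}
\partial_\tau W+\dv(VW)=0,\qquad V=\bv[W]+R_\xi W+Z,\qquad Z=\frac{U_j(\xi+\eta y)-U_j(\xi)}{\eta A_j}.
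\end{equation}
Here $\bv+R_\xi$ has the kernel $(\xi_1+\eta y_1)^{-1}\nabla_y^\perp G(\xi+\eta y,\xi+\eta y')$. By Lemma \ref{BS} (ii), the kernel of $R_\xi$ has the form
$$
\eta\,\big(a_1\nabla^\perp\ln|y-y'|+a_2\ln|y-y'|+a_3\big),
$$
where the $a_i$ and their derivatives in $(\xi,y,y')$ are $O^*(1)$ for $|y|,|y'|\le\tau_*^2$. On that disc, $R_\xi$ and $\nabla_\xi R_\xi$ therefore have norm $O^*(\eta)$ from $L^2$ to $H^1$, from $L^\infty$ to $L^\infty$ and from $W^{1,4}_0$ to $W^{2,4}$. Also $Z=O^*(\ep)$ in $C^2$, and $\dv V=-u^r/(rA_j)=O^*(\ep)$.

The function $W$ has zero mean. Its supremum and the area of its support are $\lesssim1$, because $q_j$ is transported. Hence $|V|\lesssim1$: \emph{the support of $W$ spreads at an absolutely bounded speed}, and so it stays in the above disc.

\begin{Lemm}\label{far}
For odd $j$ and $0\le\tau\le\tau_*$,
$$
[\omega_j]_j\lel\eta^4A_j,\qquad\frac d{d\tau}\int H\omega_j\,dx=m_j\big(\B(W,W)+O^*(\ep)\big).
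$$
\end{Lemm}

\begin{proof}
Let $\bp=\int yW$, and write $Z=A_j^{-1}\nabla U_j(\xi)y+\eta Z_2$ by Taylor's formula. Since $\int\bv[W]W=0$,
\begin{equation}\label{p}
\bp'=A_j^{-1}\nabla U_j(\xi)\,\bp+\int(R_\xi W+\eta Z_2)W,\qquad\bp(0)=0 .
\end{equation}
So $|\bp|\lel\eta$. The first bound now follows from
\begin{equation}\label{taylor}
\ell_j^{-2}\!\int\chi\Big(\frac x{\ell_j}\Big)\omega_j=\eta^4A_j\Big(\nabla\chi(\xi)\cdot\frac\bp\eta+\int\!\!\int_0^1(1-\theta)\nabla^2\chi(\xi+\theta\eta y)[y,y]\,W\,d\theta\,dy\Big).
\end{equation}

Next, $\frac d{dt}\int H\omega_j=\int\omega_j\,u\cdot\nabla H$. By the first bound and \eqref{geo}, the other rings contribute $O^*(\ep A_jm_j)$. The ring itself contributes
$$
-\frac12\iint(\mathcal DG)\,\omega_j(x)\omega_j(x')\,dx\,dx',\qquad\mathcal D=-r\partial_r+2z\partial_z-r'\partial_{r'}+2z'\partial_{z'} .
$$
We use Lemma \ref{BS} (ii), with $a=\frac1{2\pi}$ and $\mathcal Da=-\frac1{2\pi}$ at $(x_*,x_*)$. On the support,
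$$
\ell_j^{-1}\mathcal DG=\frac1{2\pi}\Big(\ln|y-y'|-3\frac{(y_2-y'_2)^2}{|y-y'|^2}\Big)+\text{constant}+O^*(\ep).
$$
The constant disappears because $W$ has zero mean.
\end{proof}

\subsection{Existence}
We apply Proposition \ref{vortex} (ii) with $\gamma$ defined by $e^{\gamma\tau_*}=\ep^{-1/8}$. This number depends only on $h$. Let $P^u,P^c$ be the associated projections.

\begin{Prop}\label{quiet}
For every odd $n$ there is an array, called quiet, with $W_j-\Wb\in\X^u$, whose thin rings all satisfy
\begin{equation}\label{q}
\|W(\tau)-\Wb\|_{W^{1,4}}\le\ep^{3/4},\qquad\supp W(\tau)\subset B(0,5/2),\qquad0\le\tau\le\tau_* .
\end{equation}
\end{Prop}

\begin{proof}
Let $W_j=\Wb+f_j$, where each $f_j$ ranges over the unit ball of $\X^u$ for the $C^1$ norm. For the ring $j$, the function $f=W-\Wb$ solves
$$
\partial_\tau f=Lf+F_j,\qquad F_j=-\dv\big(\bv[f]f+(R_\xi W+Z)W\big).
$$
Let $\chi\in C_c^\infty(B)$ be equal to $1$ on $B(0,5/2)$. Let $\widetilde F_j$ be the radial retraction of $P^u(\chi F_j)$ onto the ball of radius $\ep^{9/10}$ of $\X^u$. The map
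$$
(f_j)_j\longmapsto\Big(-\int_0^{\tau_*}e^{-\tau L}\widetilde F_j(\tau)\,d\tau\Big)_j
$$
is continuous, and its components are $O^*(\ep^{9/10})$. By Brouwer's theorem it has a fixed point. We prove \eqref{q} for this point, by continuity in $\tau$.

As long as \eqref{q} holds, $\|F_j\|_\X\lel\ep$, and so $\widetilde F_j=P^uF_j$. Then
$$
P^uf(\tau)=-\int_\tau^{\tau_*}e^{(\tau-\tau')L}\widetilde F_j\,d\tau',\qquad P^cf(\tau)=\int_0^\tau e^{(\tau-\tau')L}P^cF_j\,d\tau',
$$
which gives $\|f\|_\X\lel\ep^{7/8}$. To recover derivatives, write
$$
\partial_\tau f+V\cdot\nabla f=-\bv[f]\cdot\nabla\Wb+F',\qquad F'=-f\dv V-\dv\big((R_\xi W+Z)\Wb\big).
$$
We have $\|F'\|_{W^{1,4}}\lel\ep$ and $\|V-\Vb\|_{C^1(B)}\lesssim\ep^{3/4}$. The derivatives of the flow of $\Vb$ grow polynomially. Pulling $V-\Vb$ back by this flow, we see that the flow of $V$ and its inverse have Lipschitz constants $O^*(1)$. The term $\bv[f]\cdot\nabla\Wb$ is controlled in $L^2$, $L^4$ and $W^{1,4}$ by the norms of $f$ in $\X$, $L^2$ and $L^4$ respectively. Three integrations along the flow thus give $\|f\|_{W^{1,4}}\lel\ep^{7/8}$. Finally, the radial component of $V$ is $O(\ep^{3/4})$. Both conditions in \eqref{q} are improved.
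\end{proof}

\begin{Prop}\label{limit}
Assume $\mu\rho^{3/p}<1$. Consider a sequence of arrays with $n\to\infty$ and $W_j-\Wb\in\X^u$. Along a subsequence, the vorticities converge in $C([-T,T];L^p(\R^3))$. If $u$ is the limit velocity, then $Tu(Tt,x)$ belongs to $\mathcal S_{p,\alpha}$, for some $\alpha>0$ depending only on $h$ and $\ep$.
\end{Prop}

\begin{proof}
For fixed $j$, the data of the ring $j$ are bounded in every $C^m$. Its own velocity is Lipschitz by \eqref{decay}, and the velocity of the other rings is smooth near its support by \eqref{ext}, uniformly in $n$. The usual propagation of H\"older regularity \cite{MB} bounds $\omega_j$ and $\partial_t\omega_j$ in every $C^m$, uniformly in $n$. By a diagonal extraction, each $\omega_j$ converges in $C([-T,T];C^m)$ for all $m$.

The ring $j$ lies in $\{|x|\lesssim(e^2\rho)^j\}$ and satisfies $\|\omega_j\|_{L^p(\R^3)}\lesssim A_j\ell_j^{3/p}$, which is summable. So the vorticities converge in $C_tL^p$ and the velocities in $C_t(L^2\cap W^{1,p})$. The limit is a weak solution with constant energy, smooth outside the origin.

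Summing the second bound of \eqref{decay} gives $\|\nabla u(t)\|_{L^\infty}\le C/|t|$. The two other bounds show that the vorticity of the ring $j$ is at most $Ct^{-2}\mu^{-j}$ in $L^\infty$ and at most $C^{j+1}$ in $C^1$, where $C$ depends on $h$ and $\ep$. By interpolation the $C^\alpha$ norms are summable for small $\alpha$, locally uniformly in $t\ne0$.
\end{proof}

\subsection{Non-uniqueness}
Let $n$ be odd and let $\omega^1$ be a quiet array. Let $\omega^2$ be the array obtained from it by adding $\zeta\re w$ to $W_n$. Each thin ring of each array is described in its own moving frame. The prefix $\delta$ denotes the difference between the second array and the first, and rings of index larger than $n$ are zero. We measure what a ring receives, what it emits, and what the inner rings emit together, by
$$
J_j=\|\delta U_j\|_{C^3(\mathcal R)},\qquad E_j=[\delta\omega_j]_j,\qquad
I_k=\sup_{\|\chi\|_{C^3(\R^2)}\le1}\Big|\int\chi(x/\ell_k)\,H\sum_{j\ge k}\delta\omega_j\,dx\Big| .
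$$
For $t\le2T_k$ and $i<k$, Lemma \ref{BS} (i), \eqref{mass} and \eqref{geo} give
\begin{gather}
I_k\le C\ell_k^5E_k+I_{k+1},\qquad I_k\lesssim A_k\ell_k^5,\label{I}\\
J_i\lesssim\sum_{j<i}E_j+\ell_i^{-5}\Big(\sum_{i<j<k}\ell_j^5E_j+I_k\Big).\label{J}
\end{gather}

In the next lemma a semigroup estimate in a weak norm is paired with a transport estimate in a stronger one, as in \cite{BGS}.

\begin{Lemm}\label{resp}
If $j$ is even and $t\le2T_j$, then
\begin{equation}\label{even}
E_j(t)\lesssim b_j\int_0^tJ_j .
\end{equation}
If $j$ is odd, put $d=\delta W$, $S=A_j^{-1}\nabla\delta U_j(x_*)$ and $\Jb=A_j^{-1}\sup_{[0,t]}J_j$. As long as $\tau\le\tau_*$ and $W^2$ is supported in $B$,
\begin{align}
\|d(\tau)\|_{L^2}&\lesssim\|d(0)\|_{L^2}+\int_0^\tau\big(\|d\|_\X+|S|+\ep^{1/2}\Jb\big)d\tau',\label{d1}\\
\|\partial_\tau d-Ld+\dv(\Wb Sy)\|_\X&\lesssim\|d\|_{L^2}^{3/2}+\ep^{1/2}\big(\|d\|_{L^2}+\Jb\big),\label{d2}\\
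E_j&\lel\eta^4A_j\Big(\sup_{[0,\tau]}\|d\|_{L^2}+\tau\Jb\Big),\label{d3}\\
\|V^2-\Vb\|_{L^\infty(B)}&\lesssim\ep^{3/4}+\|d\|_{L^2}^{1/2}.\label{d4}
\end{align}
\end{Lemm}

\begin{proof}
For even $j$ we have $(\partial_t+u^2\cdot\nabla)\delta q_j=-\delta u\cdot\nabla q^1_j$, and $|\nabla q_j^1|\lesssim b_j\ell_j^{-2}$ by Theorem \ref{reg}. So $y=b_j^{-1}\ell_j^{-1/2}\|\delta q_j\|_{L^2(r\,dx)}$ satisfies $\dot y\lesssim b_jy+J_j$ and $y(0)=0$. Since $b_jt\le1$ and $E_j\lesssim b_jy$, we get \eqref{even}.

Let $j$ be odd. The equation of the center gives $|\delta\xi|\lesssim\tau\Jb$. By \eqref{W},
$$
\delta V=\bv[d]+Sy+V',\qquad\|V'\|_{H^1(B)}\lel\ep\big(\|d\|_{L^2}+\Jb\big).
$$
Since $d$ is bounded, $\|\bv[d]\|_{L^\infty}\lesssim\|d\|_{L^4}\lesssim\|d\|_{L^2}^{1/2}$, and \eqref{d4} follows from \eqref{q}. The equation for $d$ is
$$
\partial_\tau d+\dv(V^2d)+\dv(W^1\delta V)=0 .
$$
By \eqref{q} and the embedding $H^1\subset L^4$,
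$$
\|\dv(W^1\delta V)\|_{L^2}\lesssim\|d\|_\X+|S|+\ep^{1/2}(\|d\|_{L^2}+\Jb).
$$
As $\dv V^2=O^*(\ep)$ and $\ep^{1/2}\tau_*\le1$, the $L^2$ energy estimate gives \eqref{d1}. The expression in \eqref{d2} equals
$$
-\dv\big((V^2-\Vb)d+(W^1-\Wb)\delta V+\Wb V'\big),
$$
and we bound the field inside the divergence in $L^2$. Finally, take the difference of the two equations \eqref{p} and use $|\bp|\lel\eta$. This gives $|\delta\bp|\lel\eta(\sup\|d\|_{L^2}+\tau\Jb)$. The difference of the two identities \eqref{taylor} then gives \eqref{d3}.
\end{proof}

The rings outside the ring $k$ grow more slowly than it does, so they only follow the signal that they receive.

\begin{Lemm}\label{outer}
Let $k\le n$ and $t_0\le T_k$. Let $\Ib(t)=\Ib(0)e^{A_kt}>0$, and assume $I_k\le\Ib\le\ep^{-1}A_k\ell_k^5$ on $[0,t_0]$. Then $\sum_{j<k}E_j\le\rho^5\ell_k^{-5}\,\Ib$ on $[0,t_0]$.
\end{Lemm}

\begin{proof}
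We assume, by continuity, that $J_j\le C'\ell_j^{-5}\Ib$ for all $j<k$, where $C'$ is twice the constant in \eqref{J}. We claim that
\begin{equation}\label{slave}
\ell_j^5E_j\lel\ep A_jt\,\Ib\lel\ep\mu^{j-k}\,\Ib .
\end{equation}
For even $j$ this follows from \eqref{even}. For odd $j$ let $D=C'A_j^{-1}\ell_j^{-5}\Ib$. Then $\Jb\le D\le\ep^2$, the function $e^{-\tau}D$ is nondecreasing, and $d(0)=0$. While $\|d\|_{L^2}\le\ep$, \eqref{d4} keeps the support of $W^2$ in $B$. Duhamel's formula with \eqref{d2} and $\|e^{\tau L}\|\lesssim e^\tau$, followed by \eqref{d1}, gives
$$
\|d\|_{L^2}\lel\tau D\Big(1+\ep^{1/2}\sup_{[0,\tau]}\|d\|_{L^2}/D\Big).
$$
Hence $\|d\|_{L^2}\lel\tau D$, which is much smaller than $\ep$, and \eqref{d3} proves the claim. The right side of \eqref{slave} is summable over $j<k$. Inserting it in \eqref{J} improves the assumption on $J_j$, and the lemma follows from \eqref{slave}.
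\end{proof}

We come to the relay. We have no precise information on a ring once it has left the linear regime. However, two consecutive thin rings have almost the same eigenvalue. The linear phase of the inner one therefore excites the outer one resonantly, and its effect exceeds that of the nonlinear phase by a factor of order $1/h$.

\begin{Prop}\label{relay}
There are absolute constants $\beta_0,C_0>0$ such that the following holds if $h$, and then $\ep$, are small enough. For every odd $k\le n$ there exist a time $t_k$ with $N/2\le A_kt_k\le N/h$ and a complex number $\beta_k$ with $|\beta_k|=\beta_0$ such that, with
$$
\theta=A_k(t-t_k),\qquad M_k(\theta)=m_k^{-1}\int H\sum_{j\ge k}\delta\omega_j\,dx
$$
and $t$ ranging over $[0,T_k]$,
\begin{gather}
I_k\le\ep^{-1/10}\,m_k\min(1,e^{\theta/\mu}),\label{Ha}\\
\int e^{-\theta/\mu^2}\big|M_k(\theta)-\mathbf 1_{\theta<0}\re(\beta_ke^{\lambda\theta})\big|\,d\theta\le C_0.\label{Hb}
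\end{gather}
\end{Prop}

\begin{proof}
We first draw a consequence of \eqref{Hb}. The range of $\theta$ contains $[-N/2,0]$, and $\lambda$ is not real. Hence
$$
\int_{\theta<0}e^{-\lambda\theta/\mu^2}\re(\beta_ke^{\lambda\theta})\,d\theta=\frac{\beta_k}{2\lambda(1-\mu^{-2})}+O(\beta_0).
$$
If $h$ is small compared with $\beta_0/C_0$, then \eqref{Hb} implies
\begin{equation}\label{res}
\Big|\int e^{-\lambda\theta/\mu^2}M_k\,d\theta\Big|\approx\int e^{-\theta/\mu^2}|M_k|\,d\theta\approx\frac{\beta_0}h ,
\end{equation}
with implied constants independent of $\beta_0$ and $C_0$.

We argue by downward induction on $k$. So let $k=n$, or assume the statement for $k+2$. We use the notation of Lemma \ref{resp} for the ring $k$, with $\tau=A_kt$. A small absolute constant $\delta_0$ is fixed in Step 2. The constants $\beta_0$ and $C_0$ are determined in Step 4, independently of $h$.

\smallskip\noindent\textbf{Step 1: the linear response.}
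Let $k<n$. Put $\tau_1=A_kt_{k+2}$ and
$$
s(\tau)=\mu^2\zeta\,M_{k+2}\big(\mu^2(\tau-\tau_1)\big),\qquad0\le\tau\le\tau_*/\mu^2 .
$$
Note that $m_{k+2}=\mu^2\zeta A_k\ell_k^5$. By Lemma \ref{BS} (i), the rings $j\ge k+2$ contribute to $\delta U_k$ the field
\begin{equation}\label{input}
A_k\,s(\tau)\,U_*+O(\rho\,\ell_k^{-5}I_{k+2})\quad\text{in }C^3(\mathcal R),\qquad U_*=r^{-1}\nabla^\perp\varphi_0 .
\end{equation}
The field $U_*$ is irrotational, so $S_*=\nabla U_*(x_*)$ is symmetric. Its off-diagonal entry is the value at $x_*$ of $\frac{15}2rz(3|x|^2-7z^2)|x|^{-9}$, which is not zero. So $f_*=-\dv(\Wb S_*y)$ satisfies $\varpi(f_*)\ne0$. Define
$$
d_{\rm lin}(\tau)=\int_0^\tau s(\tau')e^{(\tau-\tau')L}f_*\,d\tau',\qquad
a=\varpi(f_*)\int_0^{\tau_*/\mu^2}e^{-\lambda(\tau-\tau_1)}s(\tau)\,d\tau .
$$
By \eqref{res} for $k+2$, and for small $h$,
\begin{equation}\label{a}
\zeta\le|a|\lesssim\zeta/h,\qquad\int e^{-(\tau-\tau_1)}|s(\tau)|\,d\tau\lesssim|a| .
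\end{equation}
If $k=n$ we put instead $\tau_1=0$, $s=0$, $a=\zeta$ and $d_{\rm lin}=\re(\zeta e^{\lambda\tau}w)$.

Define $\tau_2=A_kt_k$ by $|a|e^{\tau_2-\tau_1}=\delta_0$, so that $\theta=\tau-\tau_2$. We have $N/2\le\tau_2-\tau_1\le N$. Hence
$$
N/2\le\tau_2\le N/(h\mu^2)+N\le N/h\le\tau_*/\mu^2 .
$$
Let $Y=\ep^{-1/10}\min(\zeta,e^\theta)$. Since $\zeta e^{\tau-\tau_1}\le e^\theta$, estimate \eqref{Ha} for $k+2$ gives, for $\tau\le\tau_2$,
\begin{equation}\label{Y}
I_{k+2}\lesssim A_k\ell_k^5\,Y,\qquad|s|\lesssim Y .
\end{equation}
By Proposition \ref{vortex} (i) and \eqref{a}, for $\tau\le\tau_2$,
\begin{equation}\label{lin}
\|d_{\rm lin}\|_\X+\int_0^\tau|s|\lesssim\delta_0e^\theta,\qquad\big\|d_{\rm lin}-\re\big(ae^{\lambda(\tau-\tau_1)}w\big)\big\|_\X\le\ep .
\end{equation}
For the second bound, note that the error is at most
$$
C\int_0^\tau e^{(\tau-\tau')/2}|s|\,d\tau'+C\int_\tau^{\tau_*/\mu^2}e^{\tau-\tau'}|s|\,d\tau'\lesssim\ep^{-1/10}\zeta^{1/2},
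$$
because $|s(\tau')|\lesssim\ep^{-1/10}\zeta\min(1,e^{\tau'-\tau_1})$ and $e^{\tau-\tau_1}\le1/\zeta$.

\smallskip\noindent\textbf{Step 2: the growth phase.}
We show by continuity that on $[0,\tau_2]$, for an absolute constant $C_1$,
\begin{equation}\label{bs}
\|d\|_{L^2}\le C_1\delta_0e^\theta,\qquad\supp W^2\subset B,\qquad J_k+\ell_k^{-5}I_k\le\ep^{-1/5}A_ke^\theta .
\end{equation}
These conditions hold strictly at $\tau=0$ if $C_1$ is large. As long as they hold, Lemma \ref{outer} and \eqref{d3} give
$$
\sum_{j<k}E_j\le\rho^4A_ke^\theta,\qquad E_k\le A_ke^\theta .
$$
By \eqref{J} and \eqref{Y}, $J_{k+1}\lesssim A_k(e^\theta+\rho^{-5}Y)$. So \eqref{even} yields
\begin{equation}\label{next}
\rho^5E_{k+1}\lel\ep A_k(\rho^5e^\theta+Y).
\end{equation}
Adding the contributions of all the rings to $\delta U_k$, and using \eqref{input}, we find
\begin{equation}\label{S}
\Jb\lesssim Y+\ep^{1/2}e^\theta,\qquad|S-s\,S_*|\lesssim\ep^{1/2}e^\theta .
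\end{equation}
With \eqref{I}, this gives $J_k+\ell_k^{-5}I_k\lesssim\ep^{-1/10}A_ke^\theta$, which improves the last condition in \eqref{bs}. Duhamel's formula, \eqref{d2} and \eqref{S} give
\begin{equation}\label{nl}
\|d-d_{\rm lin}\|_\X\lesssim(C_1\delta_0e^\theta)^{3/2}+\ep^{1/4}e^\theta .
\end{equation}
If $C_1^3\delta_0\le1$, then \eqref{lin}, \eqref{nl} and \eqref{d1} imply $\|d\|_{L^2}\le C_2\delta_0e^\theta$, with $C_2$ independent of $C_1$ and $\delta_0$. We take $C_1\ge2C_2$. By \eqref{d4}, the radius of $\supp W^2$ increases by $O(\ep^{3/4}\tau_*+(C_1\delta_0)^{1/2})$, which is less than $1/2$ for small $\delta_0$. This fixes $\delta_0$ and proves \eqref{bs}.

\smallskip\noindent\textbf{Step 3: proof of \eqref{Ha}.}
Let $\theta\le0$. We combine \eqref{I}, \eqref{d3}, \eqref{Y}, \eqref{next} and \eqref{S}. Since $\rho^5\le\eta^4$, we get $I_k\lel m_k(e^\theta+\eta^{-4}Y)$. By the choice of $\rho$,
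$$
\eta^{-4}Y\le\ep^{-17}\zeta^{1-1/\mu}e^{\theta/\mu}\le e^{\theta/\mu}.
$$
For $\theta\ge0$ we use \eqref{I} and apply Lemma \ref{far} to each of the two arrays. In both cases
\begin{equation}\label{Ha2}
I_k\lel m_k\min(1,e^{\theta/\mu}).
\end{equation}
The constants here do not depend on $k$, so \eqref{Ha} holds for small $\ep$.

\smallskip\noindent\textbf{Step 4: proof of \eqref{Hb}.}
Let
$$
\beta_k=2\lambda^{-1}\B(\Wb,w)\,a\,e^{\lambda(\tau_2-\tau_1)} .
$$
Its modulus $\beta_0=2\delta_0|\B(\Wb,w)/\lambda|$ is an absolute constant, positive by Proposition \ref{vortex} (iii). By \eqref{I} and Lemma \ref{far}, $M_k=\widetilde M+O(\ep)$, where $\widetilde M=m_k^{-1}\int H\delta\omega_k$ satisfies
\begin{equation}\label{Mp}
\widetilde M'(\theta)=\B(W^2,W^2)-\B(W^1,W^1)+O^*(\ep).
\end{equation}

$\bullet$ \emph{Case 1: $\theta\le-\sqrt N$.} By \eqref{Ha2}, this range contributes $O^*(e^{-h\sqrt N/2})$ to \eqref{Hb}. This is less than $1$ for small $\ep$.

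$\bullet$ \emph{Case 2: $-\sqrt N\le\theta\le0$.} The form $\B$ is bounded on $L^2(B)$, and $\B(\Wb,\cdot)$ is bounded on $\X$. By \eqref{q}, \eqref{bs}, \eqref{lin} and \eqref{nl}, equation \eqref{Mp} becomes
$$
\widetilde M'(\theta)=\re(\lambda\beta_ke^{\lambda\theta})+O(e^{3\theta/2}+\ep^{1/4}).
$$
We integrate from $-\sqrt N$, where \eqref{Ha2} applies, and obtain
$$
|M_k(\theta)-\re(\beta_ke^{\lambda\theta})|\lesssim e^{3\theta/2}+O^*\big(e^{-\sqrt N/\mu}+\ep^{1/4}\big).
$$
The first term contributes $O(1)$ to \eqref{Hb}. The weight is at most $e^{\sqrt N/\mu^2}$, so the contribution of the second term tends to $0$ with $\ep$.

$\bullet$ \emph{Case 3: $\theta\ge0$.} The functions $W^1,W^2$ are bounded in $L^1\cap L^\infty$, and their supports have radius $\lesssim1+\theta$. So \eqref{Mp} and Case 2 give $|M_k|\lesssim(1+\theta)^2$, and this range contributes $O(1)$.

Thus \eqref{Hb} holds with an absolute constant $C_0$, and the induction is complete.
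\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Fix $h$, and then $\ep$, as required above and so that $\mu\rho^{3/p}<1$ and $2T_0\le T$. For odd $n$ and $\vartheta\in[0,1]$, let $\omega^{n,\vartheta}$ be the array obtained from a quiet one by adding $\vartheta\zeta\re w$ to $W_n$. We apply \eqref{res} with $k=1$. Since $|\theta|\le\tau_*$, there is $c_*>0$ independent of $n$ such that
\begin{equation}\label{gap}
\sup_{0\le t\le T_1}\|\omega^{n,1}(t)-\omega^{n,0}(t)\|_{L^p(\R^3)}\ge c_* .
\end{equation}
By Proposition \ref{limit}, along a subsequence, $\omega^{n,0}$ and $\omega^{n,1}$ converge in $C([-T,T];L^p)$ to limits $\omega^{(0)}$ and $\omega^{(1)}$. The perturbation of the ring $n$ tends to $0$ in $L^p$. So $\omega^{n,\vartheta}(0)\to\omega^{(0)}(0)$, uniformly in $\vartheta$.

By \eqref{gap}, there are a time $t_0\in\,]0,T_1]$ and a test function $\chi$ such that the functional
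$$
\mathcal F(\omega)=\int\chi\,\big(\omega(t_0)-\omega^{(0)}(t_0)\big)\,dx
$$
equals $1$ at $\omega^{(1)}$. Let $c\in\,]0,1[$. The map $\vartheta\mapsto\mathcal F(\omega^{n,\vartheta})$ is continuous. So for large $n$ in the subsequence there is $\vartheta_n$ with $\mathcal F(\omega^{n,\vartheta_n})=c$. A further extraction gives a limit $\omega^{(c)}$ with $\mathcal F(\omega^{(c)})=c$ and $\omega^{(c)}(0)=\omega^{(0)}(0)$.

For $c\in[0,1]$ let $u^c$ be the velocity of $\omega^{(0)}$ for $t\le0$, and that of $\omega^{(c)}$ for $t\ge0$. The two pieces agree at $t=0$ and are continuous in $L^2\cap W^{1,p}$. So $u^c$ is a weak solution on $[-T,T]$, and after the rescaling of Proposition \ref{limit} it belongs to $\mathcal S_{p,\alpha}$.

If $c\ne c'$, then $u^c$ and $u^{c'}$ differ at one positive time. Both are Lipschitz, locally uniformly in $t>0$. If they agreed at some positive time, the $L^2$ energy estimate for their difference, run forward and backward, would make them agree at all positive times. Hence they differ at every $t>0$.
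\end{proof}

\end{document}
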